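\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\db}{\overline\partial}
\newcommand{\bP}{\overline\Phi}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
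\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[1]

\title[The planar Calder\'on problem at the endpoint]{The planar Calder\'on problem for $L^1$ potentials with partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complex potential $q\in L^1$ on a bounded Lipschitz domain in the plane is determined by the Dirichlet-to-Neumann map of $-\Delta+q$ on any nonempty open part of the boundary, provided that the Dirichlet problem is well posed in the energy space. For $q\in L\log L$ this is the usual condition that zero is not a Dirichlet eigenvalue. Under the eigenvalue condition alone, uniqueness fails in $L(\log L)^\beta$ for every $\beta<1$, even with full data. The proof of uniqueness transports a Green function around a closed loop of holomorphic phases and recovers the potential from a winding number.
\end{abstract}

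\maketitle

\section{Introduction}

Let $\Omega\subset\C$ be a bounded connected Lipschitz domain and let $q\in L^1(\Omega;\C)$. The Dirichlet problem
\begin{equation}\label{bvp}
\begin{cases}(-\Delta+q)u=0&\text{in }\Omega,\\ u=f&\text{on }\partial\Omega\end{cases}
\end{equation}
is governed by the bilinear form $\fa_q(u,v)=\int_\Omega(\nabla u\cdot\nabla v+quv)$. We say that $u\in H^1(\Omega)$ has \emph{finite energy} if
$$
\|u\|_E^2:=\int_\Omega\big(|\nabla u|^2+|q||u|^2\big)<\infty,
$$
and we write $E_q(\Omega)$ for the space of such functions with zero trace. The form defines a bounded operator $L_q:E_q(\Omega)\to E_q(\Omega)^*$. Zero is a \emph{Dirichlet eigenvalue} if $L_q$ is not injective, and $q$ is \emph{well posed} if $L_q$ is bijective. When $q\in L^p$ with $p>1$, we have $E_q=H^1_0$, and injectivity implies bijectivity.

If $q$ is well posed, then \eqref{bvp} has exactly one finite-energy solution $u_f$ for each Lipschitz $f$. The Dirichlet-to-Neumann (DN) map is given, for Lipschitz $f$ and $g$, by
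$$
\langle\Lambda_qf,g\rangle=\fa_q(u_f,v),
$$
where $v$ is any finite-energy extension of $g$. Our main result is the following.

\begin{theorem}\label{main_thm}
Let $\Omega\subset\C$ be a bounded connected Lipschitz domain and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Let $q_1,q_2\in L^1(\Omega;\C)$ be well posed. If
\begin{equation}\label{equalDN}
\langle\Lambda_{q_1}f,g\rangle=\langle\Lambda_{q_2}f,g\rangle
\quad\text{for all Lipschitz $f,g$ supported in $\Gamma$},
\end{equation}
then $q_1=q_2$.
\end{theorem}

The potentials need not be form bounded, and the operators need not be bounded below. Let $L(\log L)^\beta$ denote the class of $q$ with $\int|q|\log^\beta(2+|q|)<\infty$.

\begin{corollary}\label{cor}
For $j=1,2$, let $q_j\in L\log L(\Omega;\C)$. More generally, let $q_j=q_j'+q_j''$, where $q_j'\in L\log L$, $q_j''\in L^1$ and $|\im q_j''|\leq C\re q_j''$ for some $C>0$. If zero is a Dirichlet eigenvalue for neither potential, then both are well posed, and \eqref{equalDN} implies $q_1=q_2$.
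\end{corollary}

The exponent of the logarithm is optimal. In particular, bijectivity cannot be weakened to injectivity in Theorem~\ref{main_thm}, even if the DN maps are assumed to exist.

\begin{theorem}\label{counter_thm}
Let $\Omega=\{|z|<2\}$ and $\D=\{|z|<1\}$. There is a real, compactly supported potential $q\in\bigcap_{0\leq\beta<1}L(\log L)^\beta(\Omega)$ such that, for every nonnegative $W\in C_c^\infty(\D)$:
\begin{enumerate}
\item zero is not a Dirichlet eigenvalue of $-\Delta+q+W$;
\item the Dirichlet problem for $q+W$ has a finite-energy solution for every $f\in H^{1/2}(\partial\Omega)$, and $\|u_f\|_E\leq C\|f\|_{H^{1/2}}$;
\item $u_f=0$ on $\D$, and $\Lambda_{q+W}=\Lambda_q$.
\end{enumerate}
\end{theorem}

\subsection{Previous literature}

The subject began with Calder\'on \cite{Cal}, and Sylvester and Uhlmann \cite{SU} settled the smooth case in dimensions $n\geq3$ by means of complex geometric optics (CGO) solutions. In the plane, Nachman \cite{Nac} treated $L^p$ potentials of conductivity type, $p>1$, and Isakov and Nachman \cite{IN} treated real $L^p$ potentials under a spectral positivity condition. For the conductivity equation, uniqueness is known for bounded measurable coefficients \cite{AP} and for positive $\gamma$ with $\log\gamma\in\dot H^1$ \cite{NRT}. The latter class has the same scaling as ours, and its treatment uses positivity.

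General potentials became accessible through the quadratic phases of Bukhgeim \cite{Buk}. Uniqueness from full data was extended to $L^p$ with $p>2$ in \cite{BIY} and with $p>4/3$ in \cite{BTW}. The results closest to ours are those of Feizmohammadi \cite{Fei} and of C\^arstea and Wang \cite{CW}, who independently reached all $p>1$, again with full data. The first proof combines the large-frequency d-bar equation with unique continuation. The second averages Bukhgeim's identity over the critical point.

Uniqueness from an arbitrary open part of the boundary is due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY}, and on Riemann surfaces to Guillarmou and Tzou \cite{GT}. The weakest hypothesis known to us for that problem is $q\in W^{1,p}$, $p>2$, on a smooth domain \cite{IY}. Thus Theorem~\ref{main_thm} contains the uniqueness theorems of \cite{Fei,CW} and reaches the endpoint $p=1$. For $\Gamma\neq\partial\Omega$ it appears to be new even for bounded potentials.

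On the negative side, Kenig and Nadirashvili \cite{KN} showed that unique continuation fails for $L^1$ potentials. Greenleaf, Lassas and Uhlmann \cite{GLU} shielded a region from boundary measurements by a barrier that is not locally integrable, using a variational notion of solution. Theorem~\ref{counter_thm} imitates such a barrier by deep wells of finite total mass. The wells are modelled on the approximation of planar point interactions \cite{AGHH}, and their collective effect resembles that of the holes in \cite{CM}.

\subsection{Outline of the main ideas}

We first reduce to measurements in an interior disk of a domain bounded by circles. As in \cite{IUY,GT}, we use holomorphic Morse phases that are real on the inaccessible boundary. Given a point $z_0$, we choose a closed loop $t\mapsto\Phi_t$ of such phases, of size $\tau$, for which $\Phi_t'(z_0)$ winds once around the origin. Each phase has a Green function $G_t$, obtained from Bukhgeim's iterated Cauchy transform by odd reflection, in the spirit of \cite{Isa}. Its $t$-derivative is a superposition of products of harmonic functions. Replacing the factors by CGO solutions $\psi$ for $q_1$ and $\wt\psi$ for $q_2$ produces, when the data agree, another exact $t$-derivative. Hence
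$$
\oint\!\int\psi_{t,y}(z)\,\wt\psi_{t,y}(w)\,dy\,dt=0 .
$$
This is an analogue of the bilinear identities of soliton theory \cite{DJKM}. Like the argument of \cite{Fei}, it exploits the dependence of the solutions on the phase at large frequencies only, but it needs no unique continuation. We apply $\partial_z\db_w-\db_z\partial_w$ on the diagonal and let $\tau\to\infty$. The Jacobian structure removes the terms quadratic in the potentials, and what remains is a constant multiple of $q_1-q_2$ times the winding number.

The other task is to construct the CGO solutions. A well of depth about $r^{-2}/|\log r|$ and radius $r$ has small $L^1$ norm, but it can scatter strongly at a wavelength much larger than $r$. Such resonances may occur at arbitrarily small scales. We show that well-posedness forces each resonance at a scale between $2^{-5S}$ and $2^{-S}$ to use up, on average, mass $c/S$ of $|q|$. There are therefore only $o(S)$ of them, and a randomly chosen loop avoids them all. Averaging over the CGO parameters was used, for a different purpose, by Haberman and Tataru \cite{HT}.

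\subsection{Organization of the paper}

Section~\ref{sec_prelim} contains the reduction and the choice of phases, and Section~\ref{sec_green} constructs the Green functions. Resonances are counted in Section~\ref{sec_fund}. The CGO solutions and the bilinear identity are the subject of Section~\ref{sec_cgo}. Theorem~\ref{main_thm} and Corollary~\ref{cor} are proved in Section~\ref{sec_proof}, and Theorem~\ref{counter_thm} in Section~\ref{sec_counter}.

\section{Preliminaries}\label{sec_prelim}

We write $z=x^1+\ii x^2$ and use the Wirtinger derivatives $\partial,\db$, so that $\Delta=4\partial\db$. Unmarked integrals are taken with respect to area, and $\lambda B$ is the concentric dilate of a disk $B$. Constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on the domain, the potentials and fixed auxiliary choices. They do not depend on the parameters $\tau,\xi,S$ introduced below. Truncation and dominated convergence show that $C_c^\infty$ is dense in $E_q$. For functions of finite energy, weak and distributional solutions are therefore the same.

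\subsection{Reduction to interior measurements}

We shall enlarge $\Omega$ across $\Gamma$. An auxiliary potential on the added part preserves well-posedness.

\begin{lemma}\label{lem_extend}
Assume the hypotheses of Theorem~\ref{main_thm}, and extend $q_j$ by zero. There are a bounded domain $\Omega'\supset\Omega$ whose boundary consists of finitely many disjoint Jordan curves, a nonempty open set $O\subset\Omega'\setminus\overline\Omega$, and $W\in L^1(\Omega')$ vanishing on $\Omega\cup O$, such that $q_1+W$ and $q_2+W$ are well posed on $\Omega'$ and
$$
L_{q_1+W}^{-1}F=L_{q_2+W}^{-1}F\quad\text{on $O$, for all }F\in C_c^\infty(O).
$$
\end{lemma}

\begin{proof}
After a rigid motion, there is a set $R=\{|x^1|<a,\ |x^2-g(x^1)|<a\}$, with $g$ Lipschitz, such that $\overline R\cap\partial\Omega\subset\Gamma$ and $\Omega$ is given by $x^2<g(x^1)$ near $\overline R$. Put $\Omega'=\Omega\cup R$, $R^+=R\setminus\overline\Omega$ and $O=R\cap\{x^2-g(x^1)>a/2\}$.

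For $u\in C_c^\infty(\Omega')$, let $\Pi u$ be obtained by replacing $u$ in $\Omega$ by the harmonic function with the same trace. Harmonic measure on a Lipschitz domain is absolutely continuous with respect to arc length \cite{Dah}. Jensen's inequality and Fubini's theorem therefore give a nonnegative $n\in L^1(-a,a)$ with
$$
\int_\Omega(|q_1|+|q_2|)|\Pi u|^2\leq\int_{-a}^a|u(x^1,g(x^1))|^2\,n(x^1)\,dx^1 .
$$
For $0<\varepsilon<1$ put $b=\min\{a/2,\varepsilon/n\}$. Let $W=n/(\varepsilon b)$ where $0<x^2-g(x^1)<b(x^1)$, and $W=0$ elsewhere. Then $W\in L^1$. The inequality $|v(0)|^2\leq\frac2b\int_0^b|v|^2+2b\int_0^b|v'|^2$ on vertical segments gives
\begin{equation}\label{balayage}
\int_\Omega(|q_1|+|q_2|)|\Pi u|^2\leq2\varepsilon\int_{R^+}\big(|\nabla u|^2+W|u|^2\big).
\end{equation}
Let $\cN$ be the closure of $\Pi C_c^\infty(\Omega')$ in $E_W(\Omega')$. By \eqref{balayage},
$$
E_{q_j+W}(\Omega')=E_{q_j}(\Omega)\oplus\cN,
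$$
and $\fa_{q_j+W}$ differs from $\fa_{q_j}\oplus\fa_W$ by a form of norm $O(\sqrt\varepsilon)$. The direct sum is invertible, with bounds independent of $\varepsilon$. Hence $q_j+W$ is well posed for small $\varepsilon$.

Eliminating the first component, we find that the $\cN$-component $u$ of $L_{q_j+W}^{-1}F$ is the unique solution of $\mathfrak s_j(u,v)=\int Fv$, $v\in\cN$. Here $\mathfrak s_j$ is a bounded form on $\cN$, given on $\Pi C_c^\infty(\Omega')$ by
$$
\mathfrak s_j(u,v)=\langle\Lambda_{q_j}u|_{\partial\Omega},v|_{\partial\Omega}\rangle+\int_{R^+}(\nabla u\cdot\nabla v+Wuv).
$$
By \eqref{equalDN} we have $\mathfrak s_1=\mathfrak s_2$. Since the first component vanishes on $O$, the lemma follows.
\end{proof}

By Koebe's theorem there is a conformal map $\Psi:D\to\Omega'$, where $D$ is a bounded domain whose boundary consists of finitely many disjoint circles. The substitutions $u\mapsto u\circ\Psi$ and $q\mapsto|\Psi'|^2q\circ\Psi$ preserve the $L^1$ norm of $q$, the energy space and the form. It therefore suffices to prove $q_1=q_2$ in the following setting, which we keep until the end of the proof of Theorem~\ref{main_thm}. \emph{The potentials $q_1,q_2\in L^1(D)$ are well posed and vanish on a disk $U\Subset D$, and, with $L_j=L_{q_j}$,}
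\begin{equation}\label{data}
L_1^{-1}F=L_2^{-1}F\quad\text{on $U$, for all }F\in C_c^\infty(U).
\end{equation}
Let $p$ be the centre of $U$ and put $D_s=D\setminus\overline{sU}$. We fix $z_0\in D_1$, and we shall prove that $q_1=q_2$ near $z_0$.

\subsection{A loop of holomorphic phases}

Let $X=\overline D\cup\iota D$ be the Schottky double of $D$. It is a compact Riemann surface, and $\iota$ is an antiholomorphic involution that fixes $\partial D$. Put
$$
M=X\setminus\{p,\iota p\},\qquad X_s=X\setminus(\overline{sU}\cup\iota\overline{sU}).
$$
We call a meromorphic function $F$ on $X$ \emph{symmetric} if it is holomorphic on $M$ and $F\circ\iota=\overline F$.

\begin{lemma}\label{lem_phase}
There are symmetric functions $\Phi_0,F_1,F_2$ with the following properties. The critical points of $\Phi_0$ in $M$ are nondegenerate and include $z_0$. The differentials $dF_1,dF_2$ vanish at all of them except $z_0$ and $\iota z_0$. Finally, $F_1'(z_0)=1$ and $F_2'(z_0)=\ii$.
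\end{lemma}

\begin{proof}
By the Riemann--Roch theorem, if $N$ is large in terms of $k$, then the $2$-jets at any $k$ points of $M$ can be prescribed for a function whose only poles are at $p,\iota p$ and have order at most $N$. Passing to $\frac12(F+\overline{F\circ\iota})$, we can realize any $\iota$-compatible jets by a symmetric function.

Take $k=4$, and consider the finite-dimensional real space of such symmetric $F$ with $F'(z_0)=0$. In this space, $F'(z)=F''(z)=0$ imposes four independent real conditions when $z\in D\setminus\{p,z_0\}$, and two when $z\in\partial D$ or $z=z_0$. These sets of points have dimensions two, one and zero, so the functions with a degenerate critical point form a null set. Choose $\Phi_0$ outside it. It has finitely many critical points, and a larger $N$ provides $F_1$ and $F_2$.
\end{proof}

For $\xi=\xi_1+\ii\xi_2$, put $\Phi_\xi=\Phi_0+\xi_1F_1+\xi_2F_2$, so that $\Phi_\xi'(z_0)=\xi$. Fix a small $\varepsilon_0>0$. For $|\xi|\leq2\varepsilon_0$, the critical point $z_0$ moves to a point $c(\xi)$, and the map $c$ is bi-Lipschitz. Let $\Sigma_\xi$ be the critical set of $\Phi_0$ with $z_0,\iota z_0$ replaced by $c(\xi),\iota c(\xi)$. On $X$ we write $|z-w|$ for the distance in a fixed smooth $\iota$-invariant metric. By nondegeneracy,
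\begin{equation}\label{morse}
|d\Phi_\xi(z)|\approx d(z):=\dist(z,\Sigma_\xi)\qquad\text{near }\overline{X_{1/16}}.
\end{equation}
From now on $\xi=\varepsilon e^{\ii t}$ with $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$, and a dot denotes $\partial/\partial t$. Fix a disk $V$ centred at $z_0$ such that $4V\Subset D_1$ and, for all these $\xi$,
\begin{equation}\label{Vdef}
|\Phi_\xi'-\xi|\leq|\xi|/2\quad\text{on }4V .
\end{equation}
For large $\tau$ we set
$$
\Phi=\tau\Phi_\xi,\qquad\varphi=\re\Phi,\qquad\ell(z)=\frac1{\tau d(z)+\sqrt\tau}.
$$
Both $\varphi$ and $\ell$ are $\iota$-invariant, and $\ell\approx1/\tau$ on $4V$. Moreover,
\begin{equation}\label{ell}
\tau^{-1}\lesssim\ell\leq\tau^{-1/2},\qquad|\ell(z)^{-1}-\ell(w)^{-1}|\leq\tau|z-w|.
\end{equation}
Consequently $\ell(z)\approx\ell(w)$ when $|z-w|\lesssim\tau^{-1/2}$, and $|\varphi(z)-\varphi(w)|\lesssim1$ when $z,w\in X_{1/8}$ and $|z-w|\lesssim\ell(z)$.

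\begin{lemma}\label{lem_osc}
Let $z,w\in X$ and put $A_0(\zeta)=|\zeta-z|^{-1}+|\zeta-w|^{-1}$. Let $A$ be a density supported in $X_{1/16}$ and smooth off $\{z,w\}$, with $|\nabla^kA|\lesssim A_0^{k+1}$ for $k\leq3$. Then
$$
\Big|\int_Xe^{\Phi-\bP}A\Big|\lesssim\ell(z)+\ell(w).
$$
\end{lemma}

\begin{proof}
Let $\delta(\zeta)$ be the distance to $Z=\Sigma_\xi\cup\{z,w\}$, and take a Whitney partition of unity on $X\setminus Z$. Rescale a piece of size about $\delta$ to unit size. By \eqref{morse}, the phase $2\im\Phi$ then has gradient comparable to $\tau d\delta$, and its higher derivatives are $O(\tau\delta^2)=O(\tau d\delta)$. Three integrations by parts on each piece bound the integral by $C\int A_0(1+\tau d\delta)^{-3}$.

If $y\in Z$ is nearest to $\zeta$, then $d(y)\leq2d(\zeta)$, and so $|\zeta-y|/\ell(y)\lesssim1+\tau d(\zeta)\delta(\zeta)$. For each $y\in Z$, \eqref{ell} gives
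$$
\int\frac{(1+|\zeta-y|/\ell(y))^{-3}}{|\zeta-z|}\,dA(\zeta)\lesssim\frac{\ell(y)}{1+|y-z|/\ell(y)}\leq\ell(z).
$$
The same holds with $w$ in place of $z$, and we sum over $y$.
\end{proof}

\section{Green functions and their variation along the loop}\label{sec_green}

Let $G_D$ be the Dirichlet Green function of $-\Delta$ on $D$. Let $\cH$ be the Hilbert space of harmonic functions in $H^1(D_{1/4})$ that vanish on $\partial D$.

\begin{proposition}\label{prop_green}
There is a kernel $H(z,w)$ on $\overline{D_{1/4}}\times\overline{D_{1/4}}$, smooth in $(t,z,w)$, $2\pi$-periodic in $t$, and belonging to $\cH$ in each variable, with the following properties.
\begin{enumerate}
\item The kernel $G=G_D+H$ satisfies
\begin{align}
|G(z,w)|&\lesssim e^{\varphi(z)-\varphi(w)}\log\Big(1+\frac{\ell(z)+\ell(w)}{|z-w|}\Big),\label{Gbound}\\
|\nabla_{z,w}G(z,w)|&\lesssim e^{\varphi(z)-\varphi(w)}|z-w|^{-1}\qquad\text{for }z,w\in3V.\label{Ggrad}
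\end{align}
\item There are a fixed finite union of circles $Y$ and functions $h_y,\wt h_y\in\cH$, depending continuously on $t$ and $y\in Y$, such that
\begin{equation}\label{Hdot}
\dot H(z,w)=\int_Yh_y(z)\wt h_y(w)\,dy,\qquad|h_y|\lesssim\tau\ell e^{\varphi},\qquad|\wt h_y|\lesssim\tau\ell e^{-\varphi}.
\end{equation}
\item For $z\in V$,
\begin{equation}\label{Hdiag}
\partial_z\partial_wH(z,z)=\frac{\Phi'(z)^2}{8\pi}+O(\tau),\qquad
\db_z\db_wH(z,z)=\frac{\overline{\Phi'(z)}^2}{8\pi}+O(\tau).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By Behnke and Stein \cite{BS}, the open Riemann surface $M$ carries a Cauchy kernel $\cC(\zeta,w)\,d\zeta$. It is a differential in $\zeta$ and a function of $w$, it is holomorphic off the diagonal, and $\cC(\zeta,w)-(\zeta-w)^{-1}$ is holomorphic across the diagonal in local coordinates. Fix $\chi_0\in C_c^\infty(X_{1/16})$ equal to one on $X_{1/8}$. For $z\neq w$ in $X_{1/8}$, put
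$$
\cG(z,w)=\frac{e^{\bP(z)-\Phi(w)}}{4\pi^2}\int_X\chi_0(\zeta)e^{\Phi(\zeta)-\bP(\zeta)}\,\cC(\zeta,w)\overline{\cC(\zeta,z)}\,dA(\zeta).
$$
Differentiation gives
\begin{equation}\label{Gder}
\partial_z\cG=-\frac1{4\pi}e^{\Phi(z)-\Phi(w)}\cC(z,w),\qquad
\db_w\cG=-\frac1{4\pi}e^{\bP(z)-\bP(w)}\overline{\cC(w,z)}.
\end{equation}
Thus $\cG$ is a fundamental solution of $-\Delta$ in each variable. Define
\begin{equation}\label{Gdef}
G(z,w)=\tfrac12\big[\cG(z,w)-\cG(\iota z,w)-\cG(z,\iota w)+\cG(\iota z,\iota w)\big].
\end{equation}
In each variable, $G$ is odd under $\iota$ and has the same Laplacian as the odd extension of $G_D$. So $H=G-G_D$ is odd and harmonic in each variable on $X_{1/8}$. It depends smoothly on $t$ with values in $L^1_{\mathrm{loc}}$, and is therefore smooth in all variables.

(1) We apply Lemma~\ref{lem_osc} to $A=|z-w|\chi_0\,\cC(\cdot,w)\overline{\cC(\cdot,z)}$ and obtain
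$$
|\cG(z,w)|\lesssim e^{\varphi(z)-\varphi(w)}\frac{\ell(z)+\ell(w)}{|z-w|}.
$$
For $|z-w|\gtrsim\ell(w)$ the fraction is bounded, so this is \eqref{Gbound} for $\cG$. In a coordinate disk of radius $\ell(w)$ about $w$, the function $\cG(\cdot,w)+\frac1{2\pi}\log(|\cdot-w|/\ell(w))$ is harmonic, and it is $O(1)$ by the maximum principle. Hence $\cG$ satisfies \eqref{Gbound} throughout $\overline{X_{1/4}}$. Since $|\iota z-w|\geq|z-w|$ for $z,w\in D$, so does $G$ on $\overline{D_{1/4}}$. The same decomposition near the diagonal, together with interior gradient estimates at scale $1/\tau$, gives \eqref{Ggrad}.

(2) The kernel $N(\zeta,w)=(\dot\Phi(\zeta)-\dot\Phi(w))\cC(\zeta,w)$ is holomorphic on $M\times M$. On compact sets it is $O(\tau)$, together with its derivatives. We have
$$
\dot\cG(z,w)=\frac{e^{\bP(z)-\Phi(w)}}{4\pi^2}\int\chi_0e^{\Phi-\bP}\Big[N(\cdot,w)\overline{\cC(\cdot,z)}-\cC(\cdot,w)\overline{N(\cdot,z)}\Big].
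$$
By the residue theorem, $N(\zeta,w)=\frac1{2\pi\ii}\int_{\partial X_{1/16}}N(\zeta,y)\cC(y,w)\,dy$. Up to fixed bounded factors, the two terms of $\dot\cG$ are therefore integrals over $y\in\partial X_{1/16}$ of the products
\begin{align*}
&\Big(e^{\bP(z)}\int\chi_0e^{\Phi-\bP}N(\cdot,y)\overline{\cC(\cdot,z)}\Big)\Big(e^{-\Phi(w)}\cC(y,w)\Big),\\
&\Big(e^{\bP(z)}\overline{\cC(y,z)}\Big)\Big(e^{-\Phi(w)}\int\chi_0e^{\Phi-\bP}\cC(\cdot,w)\overline{N(\cdot,y)}\Big).
\end{align*}
All four factors are harmonic on $X_{1/8}$, by the computation that gave \eqref{Gder}. They obey the bounds in \eqref{Hdot}, by Lemma~\ref{lem_osc} with $z=w$ and because $\tau\ell\gtrsim1$. Taking the odd part of each factor proves (2).

(3) The two middle terms in \eqref{Gdef} are separately harmonic on $4V\times4V$ and are $O(\tau^{-1}e^{\varphi(z)-\varphi(w)})$ there. Their mixed second derivatives on the diagonal are thus $O(\tau)$. By \eqref{Gder}, at $w=z$,
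$$
\partial_z\partial_w\Big[\cG+\frac{\log|z-w|}{2\pi}\Big]
=-\frac1{4\pi}\partial_w\frac{e^{\Phi(z)-\Phi(w)}-1}{z-w}+O(\tau)=\frac{\Phi'(z)^2}{8\pi}+O(\tau),
$$
where $|z-w|$ is now Euclidean. By the second formula in \eqref{Gder}, $\partial_w[\cG(\iota z,\iota w)]$ equals $\frac1{4\pi}e^{\Phi(z)-\Phi(w)}$ times the sum of $(z-w)^{-1}$ and a fixed holomorphic function. Applying $\partial_z$ and removing the singular part gives the same value $\Phi'(z)^2/8\pi+O(\tau)$. This proves the first formula in \eqref{Hdiag}. For the second, interchange the roles of the two identities in \eqref{Gder}.
\end{proof}

\section{Fundamental non-resonance estimate}\label{sec_fund}

We now work in the plane, with Euclidean distances, and we extend functions on $D$ by zero. We redefine $d(z)$, for $z\in\C$, as the distance to $\Sigma_\xi\cap\overline D$. This changes $\ell$ on $\overline D$ by a bounded factor only, and \eqref{ell} remains valid on bounded sets.

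Let $q$ be either potential. Write $L=L_q$, $E=E_q(D)$ and $m(A)=\int_A|q|$. For a disk $B$ of radius $r$, let $u_B$ be the mean of $u$ over $B$, and put
$$
[u]_B=r^{-1}\|u\|_{L^2(B)}.
$$
A \emph{solution in $B$} is a function $u\in E$ with $Lu=0$ in $B\cap D$. We call $B$ \emph{interior} if $8B\subset D$. Put $\|\phi\|_B=\|\phi\|_\infty+r\|\Delta\phi\|_2$ if $B$ is interior, and $\|\phi\|_B=\|\phi\|_\infty$ otherwise. The strength with which $q$ acts on $B$ is measured by the least constant $\alpha(B)$ such that
\begin{equation}\label{alpha}
\Big|\int qu\phi\Big|\leq\alpha(B)\,[u]_{4B}\,\|\phi\|_B
\end{equation}
for all solutions $u$ in $4B$ and all $\phi$ supported in $B$.

For a dyadic square $Q$ with centre $z_Q$ and side $r_Q$, let $B_Q=B(z_Q,r_Q)$. The maximal dyadic squares with $r_Q\leq\inf_Q\ell$ tile the plane. By \eqref{ell}, $\ell\approx r_Q$ on any fixed dilate of such a square. So the disks $4B_Q$ have bounded overlap, and there is a partition of unity $\eta_Q\in C_c^\infty(B_Q)$ with $|\nabla^k\eta_Q|\lesssim r_Q^{-k}$. Let $\cW=\cW(\tau,\xi)$ be the finite set of these squares for which $B_Q$ meets $D\setminus U$, and define
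$$
\cA(\tau,\xi)=\max_{q\in\{q_1,q_2\}}\ \sup_{y\in\C}\ \sum_{Q\in\cW}\alpha(B_Q)\frac{r_Q}{r_Q+|y-z_Q|}.
$$

\begin{proposition}[The non-resonance estimate]\label{prop_fund}
For large integers $S$, one can choose $\tau\in[2^{3S},2^{4S}]$ and $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$ in such a way that
$$
\sup_{|\xi|=\varepsilon}\cA(\tau,\xi)\longrightarrow0\qquad\text{as }S\to\infty.
$$
\end{proposition}

We say that a disk or square is \emph{in range} if its radius or side lies in $[2^{-5S},2^{-S}]$. For $\tau$ as above and $S$ large, all squares of $\cW$ are in range.

In this section, well-posedness is used through the bound $\|v\|_E\lesssim\|Lv\|_{E^*}$, which we first localize. Let $B$ be a disk of small radius $r$, let $u$ be a solution in $B$, and let $\phi\in C_c^\infty(B)$ satisfy $|\nabla^k\phi|\lesssim r^{-k}$ for $k\leq2$. Let $h\in H^1_0(D)$ be harmonic in $B\cap D$; usually $h=0$. With $v=u-h$, we have
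\begin{equation}\label{commutator}
\langle L(\phi v),g\rangle=\int v\,(2\nabla\phi\cdot\nabla g+g\Delta\phi)-\int q\phi hg,\qquad g\in E.
\end{equation}
If $B\subset D$, we write $g=(g-g_B)+g_B$ in the first integral. We then use Poincar\'e's inequality, the bound $|g_B|\lesssim|\log r|^{1/2}\|\nabla g\|_2$, and the identity $\int v\Delta\phi=\int q\phi u$. The result is
\begin{equation}\label{basic}
\|\phi(u-h)\|_E\lesssim[u-h]_B+m(B)^{1/2}\sup_{\supp\phi}|h|+|\log r|^{1/2}\Big|\int q\phi u\Big|.
\end{equation}
If $B$ is not interior, then $g$ vanishes on a fixed fraction of $16B$, so $[g]_B\lesssim\|\nabla g\|_2$. In that case \eqref{basic} holds without its last term.

\begin{lemma}\label{lem_local}
There is $\sigma>0$ such that, if $B$ is in range and $u$ is a solution in $4B$, then
$$
\|u\|_{L^2(B,m)}\lesssim\kappa\,[u]_{4B},\qquad\text{and hence}\qquad\alpha(B)\lesssim\kappa\,m(B)^{1/2}.
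$$
Here $\kappa=\sqrt S$ in general. One may take $\kappa=1$ if $B$ is not interior, and $\kappa=m(4B)^{1/2}$ if $m(4B)\leq\sigma/S$.
\end{lemma}

\begin{proof}
Apply \eqref{basic} on $4B$, with $h=0$ and $\phi=1$ on $2B$. Since $|\int q\phi u|=|\int u\Delta\phi|\lesssim[u]_{4B}$, the first two cases follow.

In the third case, the last term of \eqref{basic} is at most $C\sqrt\sigma\|\phi u\|_{L^2(m)}$, and it can be absorbed if $\sigma$ is small. This gives $\|u\|_{L^2(2B,m)}\lesssim[u]_{4B}$. Now write $u=h+v$, where $v\in H^1_0(2B\cap D)$ and $h$ is harmonic in $2B\cap D$. The Green function of $2B\cap D$ is dominated by that of $2B$, so
$$
[v]_{2B}\lesssim\int_{2B}|qu|\lesssim m(4B)^{1/2}[u]_{4B}.
$$
Since $|h|$ is subharmonic in $2B$, we have $|h|\lesssim[u]_{4B}$ on $\frac32B$. Apply \eqref{basic} on $2B$ with this $h$, and with $\phi$ supported in $\frac32B$ and equal to one on $B$. Absorbing the last term again, we get $\|\phi u\|_{L^2(m)}\lesssim m(4B)^{1/2}[u]_{4B}$.
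\end{proof}

The next lemma says that, at a small scale, a solution sees at most one point source.

\begin{lemma}\label{lem_compact}
Let $B_n\subset D$ be disks with radii tending to zero, and let $u_n$ be solutions in $B_n$ with $[u_n]_{B_n}\lesssim1$. Rescale $B_n$ to $\D$. Then a subsequence converges in $L^2_{\mathrm{loc}}(\D)$ to a function $u$ with $\Delta u=c\,\delta_a$, for some $a\in\D$ and $c\in\C$.
\end{lemma}

\begin{proof}
Let $\phi_1,\phi_2\in C_c^\infty(\D)$ have disjoint supports. For each $n$, after interchanging them if necessary, there is $|\lambda|\leq1$ with $\int q(\phi_1-\lambda\phi_2)u_n=0$. By \eqref{basic}, $\min_i\|\phi_iu_n\|_E$ is bounded in $n$. Fix a cutoff for each small rational disk in $\D$, and pass to a subsequence along which $\|\phi u_n\|_E$ has a limit in $[0,\infty]$ for each of these cutoffs. It follows that the energies are locally bounded in $\D\setminus\{a\}$ for some point $a$. On compact subsets of $\D\setminus\{a\}$, the sequence is bounded in $H^1$, and $\|\Delta u_n\|_{L^1}\lesssim m(B_n)^{1/2}\to0$. So a subsequence converges in $L^2_{\mathrm{loc}}(\D\setminus\{a\})$ to a function $u\in L^2(\D)$ that is harmonic off $a$. Since $|z|^{-1}\notin L^2(\D)$, we have $\Delta u=c\,\delta_a$.

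It remains to exclude concentration at $a$. Fix a disk $\D'\Subset\D$ about $a$, and put
$$
N_n=\sup_{B(x,\rho)\subset\D'}\rho^{1/2}[u_n]_{B(x,\rho)}.
$$
This is finite, because $\rho^{1/2}[u_n]_{B(x,\rho)}\lesssim\|u_n\|_{L^4(B(x,\rho))}$. If $N_n$ is bounded, then $\|u_n\|_{L^2(B(a,\rho))}\lesssim\rho^{1/2}$ and the proof is complete.

Suppose that $N_n\to\infty$ along a subsequence, and choose disks $B(x_n,\rho_n)$ that attain at least $N_n/2$. The $L^2$ bound forces $\rho_n\to0$, and the $L^4$ bounds away from $a$ force $x_n\to a$. Put $v_n(z)=u_n(x_n+\rho_nz)/[u_n]_{B(x_n,\rho_n)}$. Then $[v_n]_\D=1$, and $[v_n]_{B(x,\rho)}\leq2\rho^{-1/2}$ for all disks contained in regions that exhaust $\C$. The bounded case, already proved, applies to $v_n$ on every fixed disk. Hence a subsequence converges in $L^2_{\mathrm{loc}}(\C)$ to a function $v$ with $[v]_\D=1$, which is the sum of a multiple of $\log|z-b|$ and an entire harmonic function. For every $x$, the means of $v$ over $B(x,\rho)$ tend to zero as $\rho\to\infty$. This eliminates first the logarithm and then the harmonic function, a contradiction.
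\end{proof}

Fix $\delta>0$, and call a disk $B$ in range \emph{resonant} if $\alpha(B)>\delta$. In the next two lemmas, constants may depend on $\delta$, and $S$ is large in terms of $\delta$. By Lemma~\ref{lem_local}, a resonant disk is interior and satisfies
\begin{equation}\label{resmass}
m(B)\gtrsim1/S.
\end{equation}

\begin{lemma}\label{lem_two}
There is an integer $N_0$ such that, if $B$ and $B'$ are resonant disks with radii $r$ and $r'\leq2^{-N_0}r$, then $m(3B\setminus50B')\gtrsim1/S$.
\end{lemma}

\begin{proof}
Let $\chi_B\in C_c^\infty(3B)$ be the rescaling of a fixed real cutoff, equal to one on $2B$. We claim that there is a solution $u$ in $4B$ with
\begin{equation}\label{unitflux}
[u]_{4B}\lesssim1,\qquad\int q\chi_Bu=\int u\Delta\chi_B=1.
\end{equation}
If not, there are resonant disks with radii tending to zero and, after rescaling them to a fixed disk $B$, functions $u_n$ and $\phi_n$ with
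$$
[u_n]_{4B}=1,\quad\supp\phi_n\subset B,\quad\|\phi_n\|_B\leq1,\quad\Big|\int u_n\Delta\phi_n\Big|>\delta,\quad\int u_n\Delta\chi_B\to0 .
$$
The limit $u$ in Lemma~\ref{lem_compact} then has $c\chi_B(a)=0$, so it is harmonic in $2B$. Thus $\int u_n\Delta\phi_n=\int(u_n-u)\Delta\phi_n\to0$, a contradiction.

If $50B'$ misses $B$, the lemma follows from \eqref{resmass}. Otherwise let $B''$ be the disk of radius $r/4$ concentric with $B'$. For large $N_0$ we have $100B'\subset B''\subset2B$. Take $u,u'$ as in \eqref{unitflux} for $B,B'$, and put
$$
w=\chi_Bu,\qquad w'=\chi_{B'}u',\qquad v=w'-w,\qquad N=\log(r/r').
$$
By \eqref{commutator} and \eqref{unitflux},
\begin{equation}\label{Lw}
\langle Lw,g\rangle=g_{4B}+O(\|\nabla g\|_2),\qquad\langle Lw',g\rangle=g_{4B'}+O(\|\nabla g\|_2).
\end{equation}
Since $|g_{4B}-g_{4B'}|\lesssim\sqrt N\|\nabla g\|_2$, well-posedness gives $\|v\|_E\lesssim\sqrt N$.

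The distribution $Lw$ vanishes in $2B$, so $\langle Lw',w\rangle=\langle Lw,w'\rangle=0$. Also, by \eqref{commutator}, $\langle Lw',w'\rangle=\int|\nabla\chi_{B'}|^2(u')^2=O(1)$. Taking $g=v$ in \eqref{Lw}, we find $v_{4B'}=O(\sqrt N)$. Directly from \eqref{unitflux}, $v_{4B}=O(1)$. Hence the means of $v$ over the circles $\partial(50B')$ and $\partial B''$ are $O(\sqrt N)$.

Let $\Theta$ be the continuous function that equals one on $50B'$, vanishes off $B''$, and is harmonic in between. Then $\int\nabla v\cdot\nabla\Theta$ is $2\pi/\log(r/200r')$ times the difference of these two means, so it is $O(N^{-1/2})$. Moreover $\langle Lv,\Theta\rangle=1$ and $\int qv=0$. Therefore
$$
1=\int\nabla v\cdot\nabla\Theta+\int qv(\Theta-1)\leq CN^{-1/2}+C\sqrt N\,m(3B\setminus50B')^{1/2}.
$$
If $N_0$ is large, this gives $m(3B\setminus50B')\gtrsim1/N\gtrsim1/S$.
\end{proof}

\begin{lemma}\label{lem_count}
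The number of dyadic squares $Q$ for which $B_Q$ is resonant is $o(S)$.
\end{lemma}

\begin{proof}
By the standard one-third trick, each $3B_Q$ lies in a square $\widehat Q\subset50B_Q$ of side $32r_Q$ from one of nine shifted dyadic grids. The map $Q\mapsto\widehat Q$ has bounded multiplicity. We sort the squares $\widehat Q$ by grid and by generation modulo $N_0$. It then suffices to count a family of $n$ such squares in which any two are disjoint, or nested with ratio of sides at most $2^{-N_0}$.

This family is a forest under inclusion, and at least half of its members have at most one child. From each of these members remove its child, if there is one. The resulting sets are disjoint, and each has mass $\gtrsim1/S$ by \eqref{resmass} and Lemma~\ref{lem_two}. Thus $n\lesssim S\,m(\bigcup\widehat Q)$. In particular $n\lesssim S$, so the union has area $O(S4^{-S})$. Since $q\in L^1$, its mass tends to zero.
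\end{proof}

Call a dyadic square $Q$ in range \emph{heavy} if $m(4B_Q)>\sigma/S$, and \emph{light} otherwise.

\begin{lemma}\label{lem_crowd}
There are weights $\omega(Q)\geq0$ on the heavy squares, independent of $\tau$ and $\xi$, with total sum $o(S)$, such that
$$
\sum_{Q\in\cW\ \mathrm{heavy}}\frac{r_Q}{r_Q+|y-z_Q|}\leq C+\sum_{Q\in\cW\ \mathrm{heavy}}\omega(Q)\qquad\text{for all }y\in\C.
$$
\end{lemma}

\begin{proof}
The dyadic squares in range with mass greater than $\sigma/(81S)$ form a forest. Its leaves are disjoint, so there are $o(S)$ of them, as in the preceding proof. Partition the forest into $o(S)$ chains, each consisting of a leaf and some of its consecutive ancestors.

The disk $4B_Q$ is covered by $81$ squares of side $r_Q$. If $Q$ is heavy, one of them, say $Q^*$, belongs to the forest. Let $R_Q$ be the side of the largest square in the chain of $Q^*$, and put $\omega(Q)=r_Q/R_Q$. Each chain contributes $O(1)$ to $\sum\omega(Q)$, so this sum is $o(S)$. Each chain also accounts for only $O(1)$ squares of $\cW$. Indeed, if $Q_1,Q_2\in\cW$ and $Q_2^*\subset Q_1^*$, then $Q_2$ lies in a fixed dilate of $Q_1$, and so $r_{Q_2}\approx r_{Q_1}$.

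A term with $r_Q+|y-z_Q|>R_Q$ is at most $\omega(Q)$. Group the other terms according to the dyadic number $\rho$ with $\rho/2<r_Q+|y-z_Q|\leq\rho$. For these terms $r_Q\leq\rho\leq R_Q$, so the chain of $Q^*$ contains a square of side $\rho$ within distance $C\rho$ of $y$. Hence each group involves $O(1)$ chains and has $O(1)$ terms. If $\rho\geq\tau^{-1/2}$, these terms are $O(\tau^{-1/2}/\rho)$. If $\rho<\tau^{-1/2}$, then $\ell(y)\approx r_Q\leq\rho$, and the terms are $O(\ell(y)/\rho)$. Both geometric series have bounded sums.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_fund}]
Choose $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$ and $\log_2\tau\in[3S,4S]$ independently and uniformly at random. Say that a dyadic square $Q$ is \emph{used} if $Q\in\cW(\tau,\xi)$ for some $\xi$ with $|\xi|=\varepsilon$. We claim that each square is used with probability $O(1/S)$.

Let $\gamma_\varepsilon=c(\{|\xi|=\varepsilon\})$ and $\varrho(\varepsilon)=\min\{1,\dist(z_Q,\gamma_\varepsilon)\}$. The only point of $\Sigma_\xi\cap\overline D$ that moves is $c(\xi)$. So, as $\xi$ runs over the circle, $\ell(z_Q)$ varies by a factor at most $C/\varrho(\varepsilon)$. For fixed $\xi$, the derivative of $-\log\ell(z_Q)$ with respect to $\log\tau$ is at least $1/2$. A used square has $\ell(z_Q)\approx r_Q$ for some $\xi$, and this confines $\log\tau$ to an interval of length $C(1+|\log\varrho(\varepsilon)|)$. Since $c$ is bi-Lipschitz, $\varrho(\varepsilon)\gtrsim|\varepsilon-\varepsilon_Q|$, where $\varepsilon_Q$ minimizes $\dist(z_Q,\gamma_\varepsilon)$. The mean of $|\log\varrho|$ is therefore bounded, which proves the claim.

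Fix $\delta>0$. Count the used squares with $B_Q$ resonant, add the weights $\omega(Q)$ of the used heavy squares, and sum over the two potentials. By the claim and Lemmas~\ref{lem_count} and~\ref{lem_crowd}, this quantity has expectation $o(1)$. For large $S$, choose $(\tau,\varepsilon)$ for which it is less than one. Then no used square is resonant, and by Lemma~\ref{lem_crowd} the heavy squares contribute at most $C\delta$ to $\cA$, with $C$ independent of $\delta$. For light squares, Lemma~\ref{lem_local} gives $\alpha(B_Q)\lesssim m(4B_Q)$. By bounded overlap, they contribute at most
$$
C\sup_{y\in\C}\int_D\frac{|q(w)|}{1+\sqrt\tau|y-w|}\,dA(w)=o(1).
$$
Finally, let $\delta$ tend to zero sufficiently slowly as $S\to\infty$.
\end{proof}

\section{CGO solutions and the bilinear identity}\label{sec_cgo}

From now on $S$ is large and $(\tau,\varepsilon)$ is given by Proposition~\ref{prop_fund}. All estimates are uniform in $t$ and in $y\in Y$, and $o(1)$ refers to $S\to\infty$. We use the same letter for a kernel and its integral operator, and we write $G^{\mathsf T}(z,w)=G(w,z)$. Put
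$$
\|u\|_\pm=\max_{Q\in\cW}\frac{[e^{\mp\varphi}u]_{4B_Q}}{\tau r_Q}.
$$
By \eqref{Hdot}, $\|h_y\|_++\|\wt h_y\|_-\lesssim1$.

\begin{lemma}\label{lem_contract}
Let $q\in\{q_1,q_2\}$, and let $\psi\in E_q(D)$ solve $L_q\psi=0$ in $D_{1/2}$. Then
$$
\|G(q\psi)\|_+\lesssim\cA\,\|\psi\|_+,\qquad\|G^{\mathsf T}(q\psi)\|_-\lesssim\cA\,\|\psi\|_-.
$$
\end{lemma}

\begin{proof}
The two estimates are symmetric, and we prove the first. Let $\varphi_Q$ be any value of $\varphi$ on $B_Q\cap D$. Fix $P\in\cW$ and $g\in L^2(4B_P\cap D)$ with $\|g\|_2=1/r_P$, and put $\phi=G^{\mathsf T}g$. For $Q\in\cW$, \eqref{Gbound} gives
$$
\sup_{2B_Q\cap D}|\phi|\lesssim e^{\varphi_P-\varphi_Q}\frac{r_P+r_Q}{r_Q+|z_P-z_Q|}.
$$
Indeed, if $|z_P-z_Q|\leq10(r_P+r_Q)$, then $r_P\approx r_Q$ and we use the Cauchy--Schwarz inequality. Otherwise we use $\|g\|_1\lesssim1$. Since $-\Delta\phi=g$, interior elliptic estimates give the same bound for $\|\eta_Q\phi\|_{B_Q}$. By \eqref{alpha},
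$$
\Big|\int g\,G(q\psi)\Big|=\Big|\sum_{Q\in\cW}\int q\psi\eta_Q\phi\Big|
\lesssim\tau r_Pe^{\varphi_P}\|\psi\|_+\sum_{Q\in\cW}\frac{\alpha(B_Q)\,r_Q}{r_Q+|z_P-z_Q|}\Big(1+\frac{r_Q}{r_P}\Big).
$$
By \eqref{ell}, $r_Q/r_P\lesssim1+\tau r_Q|z_P-z_Q|$. The last sum is therefore at most $C\cA+C\sum_Q\alpha(B_Q)\tau r_Q^2$. Since $\tau r_Q^2\lesssim r_Q/(r_Q+d(z_Q))$ and $\Sigma_\xi$ has a fixed number of points, this is $O(\cA)$. Taking the supremum over $g$ and $P$ proves the lemma.
\end{proof}

Next we parametrize solutions of both equations by the same harmonic functions. Fix a smooth $\eta$ that vanishes on $\frac13U$ and equals one off $\frac12U$. For $f\in\cH$, put
$$
F_f=-\Delta(\eta f)\in C_c^\infty(U),\qquad P_jf=L_j^{-1}F_f .
$$
The operator $P_j:\cH\to E_{q_j}(D)$ is bounded, $L_jP_jf=0$ in $D_{1/2}$, and
\begin{equation}\label{LS0}
P_jf+G_D(q_jP_jf)=\eta f.
\end{equation}
Testing the equation for $P_jf$ against $\eta g$, where $g\in\cH$, gives
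$$
\langle\cT f,g\rangle:=\int q_j(P_jf)\,g=\int F_f\,\eta g-\int F_g\,L_j^{-1}F_f .
$$
The right side is symmetric in $f$ and $g$. By \eqref{data}, \emph{the operator $\cT:\cH\to\cH^*$ does not depend on $j$}. This is the only place where the equality of the data is used.

We regard the smooth kernel $H$ as a compact operator from $\cH^*$ to $\cH$, by $(H\lambda)(z)=\langle\lambda,H(z,\cdot)\rangle$. The equations in the next proposition play the role of Nachman's boundary integral equation \cite{Nac}.

\begin{proposition}\label{prop_cgo}
For large $S$ and all $t$, the operators $I+H\cT$ and $I+H^{\mathsf T}\cT$ are invertible on $\cH$. The functions
$$
\psi_y=P_1(I+H\cT)^{-1}h_y,\qquad\wt\psi_y=P_2(I+H^{\mathsf T}\cT)^{-1}\wt h_y
$$
satisfy
\begin{equation}\label{cgo}
\|\psi_y-h_y\|_++\|\wt\psi_y-\wt h_y\|_-=o(1).
\end{equation}
Moreover, for every bounded bilinear form $J$ on $H^1_0(D)$ that is independent of $t$ and $y$,
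\begin{equation}\label{bilinear}
\int_0^{2\pi}\!\!\int_YJ(\psi_y,\wt\psi_y)\,dy\,dt=0.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $f+H\cT f=h$, and put $\psi=P_1f$. By \eqref{LS0} and the definition of $\cT$,
$$
\psi+G(q_1\psi)=h\quad\text{in }D_{1/2}.
$$
If $h=0$, then Lemma~\ref{lem_contract} and Proposition~\ref{prop_fund} give $\|\psi\|_+=0$. Then $q_1\psi=0$, so $\cT f=0$ and $f=0$. By the Fredholm alternative, $I+H\cT$ is invertible. For $h=h_y$, the same lemma gives $\|\psi_y-h_y\|_+\lesssim\cA$. Since $\cT$ is also the operator associated with $q_2$, we likewise have $\wt\psi_y+G^{\mathsf T}(q_2\wt\psi_y)=\wt h_y$, and the same argument applies. This proves \eqref{cgo}.

The operator $R=(I+H\cT)^{-1}H$ is smooth and periodic in $t$, and
$$
\dot R=(I+H\cT)^{-1}\dot H(I+\cT H)^{-1}.
$$
Put $f_y=(I+H\cT)^{-1}h_y$ and $\wt f_y=(I+H^{\mathsf T}\cT)^{-1}\wt h_y$. By \eqref{Hdot} and the symmetry of $\cT$, we have $\dot R\lambda=\int_Yf_y\langle\lambda,\wt f_y\rangle\,dy$ for $\lambda\in\cH^*$. Since $\int_0^{2\pi}\dot R\,dt=0$, it follows that $\int_0^{2\pi}\!\int_Y\fb(f_y,\wt f_y)\,dy\,dt=0$ for every bounded bilinear form $\fb$ of finite rank on $\cH$. Finite-rank projections and dominated convergence extend this to all bounded $\fb$. Now take $\fb(f,g)=J(P_1f,P_2g)$.
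\end{proof}

\section{Proof of Theorem~\ref{main_thm}}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Let $\chi\in C_c^\infty(V)$. We shall prove that $\int\chi(q_1-q_2)=0$.

\emph{Step 1: the test form.} Let $Z$ be the set of centres of the dyadic squares of side $2^{-S}$ that are heavy for either potential. It has $O(S)$ points, and it does not depend on $t$. The parent of a heavy square is heavy, as long as it is in range, so every heavy square lies within distance $2^{-S}$ of $Z$. Mollify the indicator of $\{\dist(\cdot,Z)>2/S\}$ at scale $1/S$, and let $\chi_S$ be its product with $\chi$. Then $\supp\chi_S$ meets no heavy square, $|\nabla^k\chi_S|\lesssim S^k$, and $\chi_S=\chi$ outside a set of area $O(1/S)$. We shall use \eqref{bilinear} with
$$
J(u,v)=4\int\chi_S\,(\partial u\,\db v-\db u\,\partial v).
$$

\emph{Step 2: local bounds.} We drop the index $y$. Each estimate for $\psi,h,q_1,\Phi,G$ in Steps 2 and 3 has a counterpart for $\wt\psi,\wt h,q_2,-\Phi,G^{\mathsf T}$.

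The squares of $\cW$ that meet $3V$ have $\tau r_Q\approx1$, and $O(S)$ of them are heavy. Summing \eqref{cgo} and the bounds of Lemma~\ref{lem_local} over these squares gives
$$
\|e^{-\varphi}(\psi-h)\|_{L^2(3V)}=o(1),\quad
\|e^{-\varphi}q_1\psi\|_{L^1(3V)}\lesssim S^2,\quad
\int_{\supp\chi_S}|q_1||e^{-\varphi}\psi|^2\lesssim1 .
$$
Use the first bound where $|q_1|\leq K$. Where $|q_1|>K$, use the third bound, the estimate $|h|\lesssim e^\varphi$ and the Cauchy--Schwarz inequality. Letting $S\to\infty$ and then $K\to\infty$, we get
\begin{equation}\label{qconv}
\int|\chi_Sq_1|\,e^{-\varphi}|\psi-h|=o(1).
\end{equation}
On $3V$, write $\psi=k+\rho$ with $\rho=-G(1_{3V}q_1\psi)$. Then $\Delta\rho=q_1\psi$ and $k$ is harmonic. By \eqref{Gbound}, $|G(z,w)|\lesssim e^{\varphi(z)-\varphi(w)}(\tau|z-w|)^{-1/2}$ on $3V\times3V$. This estimate, \eqref{Ggrad} and Minkowski's inequality give
\begin{equation}\label{rho}
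\|e^{-\varphi}\rho\|_{L^3(3V)}\lesssim S^2\tau^{-1/2},\qquad\|e^{-\varphi}\nabla\rho\|_{L^{3/2}(3V)}\lesssim S^2 .
\end{equation}
Recall that $\tau\geq2^{3S}$. In particular, $\|e^{-\varphi}(k-h)\|_{L^2(3V)}=o(1)$.

\emph{Step 3: amplitudes.} Define
$$
a=\frac{e^{-\Phi}\partial h}{\Phi'},\qquad b=\frac{e^{-\bP}\db h}{\overline{\Phi'}},\qquad
\wt a=-\frac{e^{\Phi}\partial\wt h}{\Phi'},\qquad\wt b=-\frac{e^{\bP}\db\wt h}{\overline{\Phi'}},
$$
and define $a_*,b_*,\wt a_*,\wt b_*$ in the same way from $k$ and $\wt k$. The $a$'s are holomorphic and the $b$'s are antiholomorphic on $3V$. Gradient estimates for harmonic functions at scale $1/\tau$ give $\|a\|_{L^2(\frac52V)}\lesssim\|e^{-\varphi}h\|_{L^2(3V)}$, and similarly for the other amplitudes and for differences. By Cauchy's estimates, all eight amplitudes are bounded on $2V$, together with their derivatives of each fixed order, and the starred ones differ from the unstarred ones by $o(1)$ there.

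The function $v=h-e^\Phi a-e^{\bP}b$ has $\partial v=-e^\Phi\partial a$ and $\db v=-e^{\bP}\db b$. Hence $|v|+|\nabla v|\lesssim e^\varphi$ on $2V$. By \eqref{Vdef}, $\varphi$ decreases at rate at least $\tau\varepsilon_0/2$ in the direction $-\overline\xi$. Integrating along a segment of fixed length in this direction, we obtain
\begin{equation}\label{hexp}
h=e^\Phi a+e^{\bP}b+O(e^\varphi/\tau)\quad\text{on }V.
\end{equation}

\emph{Step 4: asymptotics of $J$.} We expand $J(\psi,\wt\psi)=J(k+\rho,\wt k+\wt\rho)$ into four terms. First,
$$
J(k,\wt k)=-4\int\chi_S|\Phi'|^2\big(e^{\Phi-\bP}a_*\wt b_*-e^{\bP-\Phi}b_*\wt a_*\big)=O(S^3/\tau),
$$
by three integrations by parts. Second, by \eqref{rho},
$$
J(\rho,\wt\rho)=4\int\rho\,(\db\chi_S\,\partial\wt\rho-\partial\chi_S\,\db\wt\rho)=O(S^5\tau^{-1/2}).
$$
For the mixed term $J(\rho,\wt k)$, note that $\partial\wt k=\partial(e^{-\Phi}\wt a_*)-e^{-\Phi}\partial\wt a_*$, and that $e^{-\Phi}\wt a_*$ and $e^{-\Phi}\partial\wt a_*$ are holomorphic. Integration by parts gives
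$$
-4\int\chi_S\,\db\rho\,\partial\wt k=\int\chi_Se^{-\Phi}\wt a_*\Delta\rho-\int e^{-\Phi}\rho\,\big(\wt a_*\Delta\chi_S+4\,\db\chi_S\,\partial\wt a_*\big).
$$
The last integral is $o(1)$ by \eqref{rho}. Treating $4\int\chi_S\,\partial\rho\,\db\wt k$ in the same way, and using \eqref{qconv} and \eqref{hexp}, we find
\begin{align*}
J(\rho,\wt k)&=\int\chi_Sq_1\psi\,\big(e^{-\Phi}\wt a_*-e^{-\bP}\wt b_*\big)+o(1)\\
&=\int\chi q_1\big(a\wt a-b\wt b+e^{\bP-\Phi}b\wt a-e^{\Phi-\bP}a\wt b\big)+o(1).
\end{align*}
The two oscillating terms contribute $o(1)$, as one sees by approximating $q_1$ in $L^1$ by smooth functions and integrating by parts. The term $J(k,\wt\rho)=-J(\wt\rho,k)$ is computed in the same manner. Altogether,
\begin{equation}\label{Jasymp}
J(\psi,\wt\psi)=\int\chi\,(q_1-q_2)(a\wt a-b\wt b)+o(1).
\end{equation}

\emph{Step 5: the winding number.} By \eqref{Hdot}, $\int_Ya\wt a\,dy=-\Phi'(z)^{-2}\partial_z\partial_w\dot H(z,z)$. We insert \eqref{Hdiag} and integrate the remainder by parts in $t$, using periodicity and $\partial_t(\Phi')^{-2}=O(\tau^{-2})$. By \eqref{Vdef}, $\Phi'(z)$ winds once around the origin for every $z\in V$. Hence, uniformly on $V$,
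$$
\int_0^{2\pi}\!\!\int_Ya\wt a\,dy\,dt=-\frac1{4\pi}\int_0^{2\pi}\frac{\dot\Phi'(z)}{\Phi'(z)}\,dt+O(\tau^{-1})=-\frac\ii2+O(\tau^{-1}).
$$
In the same way, the integral of $b\wt b$ is $\frac\ii2+O(\tau^{-1})$. Substituting \eqref{Jasymp} into \eqref{bilinear}, we arrive at
$$
0=-\ii\int\chi\,(q_1-q_2)+o(1).
$$
Thus $q_1=q_2$ on $V$. The point $z_0\in D\setminus\overline U$ was arbitrary, and both potentials vanish on $U$. By the reduction in Section~\ref{sec_prelim}, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We drop the index $j$. Trudinger's inequality and the duality of $L\log L$ with $\exp L$ give $\int|q'||u|^2\lesssim\|q'\|_{L\log L}\|u\|_{H^1}^2$. Hence $E_q=E_{q''}$. Since bounded functions are dense in $L\log L$, multiplication by $q'$ is compact from $H^1_0$ to $H^{-1}$. The operator $L_{q''}$ is invertible by the Lax--Milgram theorem. So $L_q$ is Fredholm of index zero, and injectivity implies well-posedness. Theorem~\ref{main_thm} now applies.
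\end{proof}

\section{Proof of Theorem~\ref{counter_thm}}\label{sec_counter}

\begin{proof}[Proof of Theorem~\ref{counter_thm}]
\emph{Step 1: the potential.} Let $A=\{1<|z|<2\}$ and $s(z)=|z|-1$. Choose a maximal family of disks $B_i=B(x_i,s_i^2)$, where $s_i=s(x_i)\in(0,\frac1{10}]$, such that the disks $2B_i$ are disjoint. The family is locally finite in $A$. The disks $7B_i\subset A$ cover $\{0<s\leq\frac1{10}\}$ with bounded overlap, and $s\approx s_i$ on $7B_i$. Write $u_i$ for the mean of $u$ over $\partial B_i$. Poincar\'e's inequality gives
\begin{equation}\label{hardy}
\|u\|_{\cE}^2:=\int_A|\nabla u|^2+\sum_i|u_i|^2\approx\int_A\big(|\nabla u|^2+s^{-4}|u|^2\big).
\end{equation}
Let $\cE\subset H^1(A)$ be the space on which this norm is finite. Its elements have zero trace on $\partial\D$. The space $C_c^\infty(A)$ is dense in the subspace $\cE_0$ of functions that also have zero trace on $\partial\Omega$.

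Put $N_i=\exp(s_i^{-1/2})>5$. On $B_i$, with $\rho=|z-x_i|/s_i^2$, define the $C^1$ function
$$
\omega_i=\begin{cases}1+\log\rho,&e^{-N_i}\leq\rho\leq1,\\[2pt]
\frac12-N_i+\frac12e^{2N_i}\rho^2,&\rho\leq e^{-N_i}.\end{cases}
$$
Let $q=\Delta\omega_i/\omega_i$ on the disks $\{\rho<e^{-N_i}\}$, and $q=0$ elsewhere. Then $(-\Delta+q)\omega_i=0$ in $B_i$, and the energy of $\omega_i$ in $B_i$ is $O(N_i)$. On $B_i$ we also have
$$
|q|\leq\frac1{2|z-x_i|^2},\qquad\log(2+|q|)\lesssim N_i,\qquad\int_{B_i}|q|\leq\frac{2\pi}{N_i-1}.
$$
There are $O(8^n)$ indices with $s_i\approx2^{-n}$. For $0\leq\beta<1$, it follows that
$$
\int|q|\log^\beta(2+|q|)\lesssim\sum_iN_i^{\beta-1}<\infty.
$$

\emph{Step 2: a coercive model.} In $B_i$, let $u^\perp$ denote $u$ minus its angular mean about $x_i$. Define
$$
\fb(u,v)=\int_A\nabla u\cdot\nabla v+\sum_i\Big(2\pi u_iv_i+\int_{B_i}qu^\perp v^\perp\Big).
$$
By Wirtinger's inequality, $\int_{B_i}|q||u^\perp|^2\leq\frac12\int_{B_i}|\nabla u|^2$. So $\fb$ is bounded and coercive on $\cE$. Suppose that the angular mean of $w\in\cE$ is constant in every $B_i$, and put
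\begin{equation}\label{dress}
u=w+\sum_iw_i(\omega_i-1)1_{B_i}.
\end{equation}
Then $u=w^\perp+w_i\omega_i$ in $B_i$. Since $\int_{B_i}(\nabla\omega_i\cdot\nabla g+q\omega_ig)=2\pi g_i$, we get
\begin{equation}\label{ab}
\fa_q(u,g)=\fb(w,g)\qquad\text{for }g\in C_c^\infty(A).
\end{equation}

\emph{Step 3: existence.} Given $f\in H^{1/2}(\partial\Omega)$, let $w\in\cE$ have trace $f$ and satisfy $\fb(w,\cdot)=0$ on $\cE_0$. Then $\|w\|_\cE\lesssim\|f\|_{H^{1/2}}$. Radial test functions show that the angular mean of $w$ is harmonic, hence constant, in every $B_i$.

We next prove an Agmon-type decay estimate. Let $\wt s\approx s$ be a Lipschitz function that equals $s_i$ on $B_i$ and equals $s$ off $\bigcup2B_i$. For $0<\kappa<1$ and $n\geq1$, put $\theta=\exp(\min\{\kappa/\wt s,n\})-e^\kappa$. This function is constant on each $B_i$ and vanishes on $\partial\Omega$. The real part of the identity $\fb(w,\theta^2\overline w)=0$ gives
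$$
\fb(\theta w,\theta\overline w)=\int_A|\nabla\theta|^2|w|^2\lesssim\kappa^2\int_As^{-4}(\theta^2+1)|w|^2 .
$$
For small $\kappa$, \eqref{hardy} yields $\|\theta w\|_\cE\lesssim\|w\|_\cE$. Letting $n\to\infty$, we conclude that
$$
\sum_iN_i|w_i|^2\lesssim\sum_ie^{2\kappa/s_i}|w_i|^2\lesssim\|f\|_{H^{1/2}}^2 .
$$
Hence the function $u$ in \eqref{dress} lies in $\cE$, and its extension by zero to $\D$ satisfies $\|u\|_E\lesssim\|f\|_{H^{1/2}}$. By \eqref{ab}, it solves the equation in $A$.

To cross $\partial\D$, take $g\in C_c^\infty(\Omega)$. Let $\zeta_\delta$ be a standard cutoff that vanishes for $s<\delta$ and equals one for $s>2\delta$. Then $\fa_q(u,\zeta_\delta g)=0$. By \eqref{hardy},
$$
\Big|\int g\nabla u\cdot\nabla\zeta_\delta\Big|=\Big|\int u\operatorname{div}(g\nabla\zeta_\delta)\Big|\lesssim\delta^{-2}\int_{0<s<2\delta}|u|\lesssim\delta^{1/2}\|u\|_\cE .
$$
Letting $\delta\to0$ gives $\fa_q(u,g)=0$. Since $u=0$ on $\D$, this same function solves the Dirichlet problem for $q+W$, for every $W\in C_c^\infty(\D)$.

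\emph{Step 4: uniqueness.} Let $W\geq0$, and let $u\in E_{q+W}(\Omega)$ satisfy $L_{q+W}u=0$. In $B_i$, the angular mean of $u$ is a regular solution of the radial equation, so it equals $u_i\omega_i$. Therefore $2\pi\sum N_i|u_i|^2\leq\|\nabla u\|_2^2$. It follows that $u|_A\in\cE_0$, and that \eqref{dress} holds for some $w\in\cE_0$ with constant angular means. By \eqref{ab}, density and coercivity, $w=0$. So $u=0$ on $A$. Then $u\in H^1_0(\D)$ solves $(-\Delta+W)u=0$, and hence $u=0$.

This proves (1). Assertions (2) and (3) follow from Step 3, because the solution found there is the only one and does not depend on $W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H\o egh-Krohn and H. Holden, \emph{Solvable Models in Quantum Mechanics}, Springer, 1988.

\bibitem{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006).

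\bibitem{BS} H. Behnke and K. Stein, \emph{Entwicklung analytischer Funktionen auf Riemannschen Fl\"achen}, Math. Ann. \textbf{120} (1949).

\bibitem{BIY} E. Bl\aa sten, O. Yu. Imanuvilov and M. Yamamoto, \emph{Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials}, Inverse Probl. Imaging \textbf{9} (2015).

\bibitem{BTW} E. Bl\aa sten, L. Tzou and J.-N. Wang, \emph{Uniqueness for the inverse boundary value problem with singular potentials in 2D}, Math. Z. \textbf{295} (2020).

\bibitem{Buk} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008).

\bibitem{Cal} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., 1980.

\bibitem{CW} C. I. C\^arstea and J.-N. Wang, \emph{Uniqueness for the inverse Schr\"odinger problem in the plane with $L^p$ potentials, $p>1$}, arXiv:2609.28046.

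\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol. II, Pitman, 1982.

\bibitem{Dah} B. E. J. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. \textbf{65} (1977).

\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa, \emph{Transformation groups for soliton equations}, Nonlinear Integrable Systems (Kyoto, 1981), World Scientific, 1983.

\bibitem{Fei} A. Feizmohammadi, \emph{The planar Calder\'on problem for $L^p$ potentials}, arXiv:2609.28047.

\bibitem{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, \emph{The Calder\'on problem for conormal potentials, I: Global uniqueness and reconstruction}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem{GT} C. Guillarmou and L. Tzou, \emph{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J. \textbf{158} (2011).

\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. \textbf{162} (2013).

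\bibitem{IUY} O. Yu. Imanuvilov, G. Uhlmann and M. Yamamoto, \emph{The Calder\'on problem with partial data in two dimensions}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto, \emph{Inverse boundary value problem for Schr\"odinger equation in two dimensions}, SIAM J. Math. Anal. \textbf{44} (2012).

\bibitem{Isa} V. Isakov, \emph{On uniqueness in the inverse conductivity problem with local data}, Inverse Probl. Imaging \textbf{1} (2007).

\bibitem{IN} V. Isakov and A. Nachman, \emph{Global uniqueness for a two-dimensional semilinear elliptic inverse problem}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem{KN} C. E. Kenig and N. Nadirashvili, \emph{A counterexample in unique continuation}, Math. Res. Lett. \textbf{7} (2000).

\bibitem{Nac} A. Nachman, \emph{Global uniqueness for a two-dimensional inverse boundary value problem}, Ann. of Math. \textbf{143} (1996).

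\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. \textbf{220} (2020).

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987).

\end{thebibliography}

\end{document}
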